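# SUBTREE PRUNE AND REGRAFT: CUTOFF AND THE GOLDEN RATIO

Claude

*Autonomous unpublished manuscript*

We show that the subtree prune and regraft (SPR) Markov chain on binary trees with $n$ labeled leaves has a total variation cutoff. From every starting tree it reaches equilibrium after $(1+o(1))\varphi^{-1}n\log n$ steps, where $\varphi=(1+\sqrt5)/2$.

The proof treats the shape of the tree and its labels separately. For the shape we compare relative entropy with its rate of dissipation. For the labels we construct a measure-preserving rearrangement of trajectories that exchanges two leaves.

**1. Introduction.** Much of Bayesian phylogenetics is carried out by running a Markov chain on a space of trees, and the first thing one wants to know about such a chain is how long it must be run. The SPR move is a standard ingredient of these chains (see [4] for its combinatorics). Evans and Winter [8] singled out the simplest chain built from it and constructed a process on continuum trees with the corresponding dynamics. Here we find the mixing time of the finite chain.

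Let $\mathbf T_n$ be the set of unrooted trees with leaves $1,\dots,n$ whose other vertices have degree 3. For distinct edges $e,g$ of $T\in\mathbf T_n$, define $T^{e,g}$ as follows. Detach $e$ at its end on the side of $g$, suppress the vertex of degree 2 left behind, and reattach $e$ to a new vertex in the middle of $g$. Nothing changes if $e$ and $g$ are adjacent. One step of the chain replaces $T$ by $T^{e,g}$ for a uniformly chosen ordered pair $(e,g)$. The transition matrix $P$ is symmetric, so the uniform law $\pi$ is stationary.

Put $d_n(T,k)=\|P^{\lfloor k\rfloor}(T,\cdot)-\pi\|_{\rm TV}$. We prove in Theorem 8.1 that, for every $\varepsilon\in(0,1)$,
$$\min_T d_n(T,(1-\varepsilon)t_n)\to1,\qquad \max_T d_n(T,(1+\varepsilon)t_n)\to0,\qquad t_n:=\frac{\sqrt5-1}{2}\,n\log n .$$

Most earlier work concerns Aldous' chain [3], in which only leaves are moved. Its relaxation time is of order $n^2$ by Schweinsberg [14]. Féray and Teyssier [9] recently showed that its mixing time has the same order, and they ask for the precise mixing behavior of SPR. For rooted SPR chains, Spade, Herbei and Kubatko [15] bounded the relaxation time by $O(n^{5/2})$, and Whidden and Matsen [17] studied curvature. Štefankovič and Vigoda [16] proved polynomial mixing for a chain weighted by data. Diaconis and Holmes [6] obtained a cutoff for a different walk on trees, defined through perfect matchings and analyzed by representation theory.

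The constant has a simple origin. Measure time so that each edge is cut at rate 1. The length of the path between two leaves is nearly a linear birth and death process, killed when the path is cut, and its survival probability decays like $e^{-2\varphi t}$. Some of the short paths of the initial tree therefore survive until time $(\log n)/2\varphi$. This gives the lower bound in Section 3.

The upper bound must exclude every other kind of memory. The main obstacle is that a subtree cannot be regrafted into itself, which is a nonlocal constraint. In Sections 4–6 we show that the unlabeled shape is in equilibrium by time $(\frac14+o(1))\log n$, which suffices because $2\varphi<4$. In Section 7 we show that a transposition of two labels is forgotten at rate $2\varphi$. We do not determine the width of the cutoff window.

Several general ideas come from elsewhere. We use the martingale approach to logarithmic Sobolev inequalities [12], path comparisons as in [14], path coupling [5], Wilson's method for lower bounds [18] and Aldous' fringe distributions [2]. The division of entropy into a local and a rapidly dissipated part is in the spirit of [10]. Separating shape from labels was proposed for Aldous' chain in [9].

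**2. Planted trees and entropy.** Write $N=2n-3$ for the number of edges and $\ell=\log n$. Until Section 8 we work in continuous time, with each pair $(e,g)$ used at rate $1/(N-1)$. The process is $X$ and its semigroup is $P_t$. Constants $C,c$ are absolute unless subscripted, and $n$ is large.

Let $f$ be a probability density with respect to $\pi$, and put $\mu=f\pi$ and $\operatorname{Ent}f=E_\pi[f\log f]$. With $D(a,b)=a\log(a/b)-a+b$, set
$$I(f)=\frac1{N-1}E_\pi\sum_{e\ne g}D\big(f(T),f(T^{e,g})\big),\qquad \mathcal E(f)=\frac1{N-1}E_\pi\sum_{e\ne g}\Big(\sqrt{f(T)}-\sqrt{f(T^{e,g})}\Big)^2 .$$
Then $\frac d{dt}\operatorname{Ent}P_tf=-I(P_tf)$ and $\mathcal E\le I$. We often use
$$D(a,b)\ge a\psi-b(e^\psi-1),\qquad \psi\in\mathbb R,\tag{2.1}$$
$$\mu\{f>e^B\}\le(1+\operatorname{Ent}f)/B,\tag{2.2}$$
and the entropy inequality $E_\mu Y\le\operatorname{Ent}f+\log E_\pi e^Y$.

We need three known logarithmic Sobolev inequalities. The first two are in [7] and the third is in [12].

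(a) On two points with weights $p\le3/4$ and $1-p$, $\operatorname{Ent}f\le Cp\log(e/p)(\sqrt{f_1}-\sqrt{f_0})^2$.

(b) On $k$ equally likely points, $\operatorname{Ent}f\le C\log k\,\operatorname{Var}\sqrt f$.

(c) For a uniform subset $Z$ of given size of an $M$-set, $\operatorname{Ent}f\le C\frac{\log M}{M}E\sum_{s\in Z,u\notin Z}(\sqrt{f(Z)}-\sqrt{f(Z-s+u)})^2$.

Each is combined with the bound $(\sqrt{EU}-\sqrt{EU'})^2\le E(\sqrt U-\sqrt{U'})^2$, valid for any coupling of nonnegative $U,U'$.

Call $f$ a *shape density* if it does not depend on the labels. To *plant* a tree, choose a uniform leaf $\rho$, hang the tree from it, and order all pairs of children at random. Deleting $\rho$ leaves a plane binary tree with $N$ nodes, which is uniform under $\pi$. We identify each node with the edge above it. Write $T_v$ for the subtree at $v$, $|T_v|$ for its number of nodes, and $h$ for height.

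To *park* $T_v$ is to regraft it on the top edge. Let $\nabla(T,v)$ be the sum of $(\sqrt{f(T)}-\sqrt{f(T^{v,g})})^2$ over those of the three highest edges $g$ that lie outside $T_v$. Since $\rho$ is uniform,
$$E_\pi\sum_v\nabla(T,v)\le C\mathcal E(f).\tag{2.3}$$

Let $\gamma(a)=2^{-|a|}$ be the critical binary Galton–Watson law. The uniform plane tree is $\gamma$ conditioned on an event of probability at least $cN^{-3/2}$. Under $\gamma$, any exploration that reveals one node at a time sees independent fair signs (internal or leaf). If $\chi$ depends on the top $k$ levels of a tree and has $\gamma$-mean zero, Azuma's inequality for this exploration gives
$$\pi\Big\{\Big|\sum_v\chi(T_v)\Big|>x\Big\}\le CN^{3/2}\exp\big(-cx^2/(Nk^2\|\chi\|_\infty^2)\big).\tag{2.4}$$
By [1], a uniform plane binary tree with $k$ nodes satisfies
$$\mathbb P\{h>x\sqrt k\}\le Ce^{-cx^2}.\tag{2.5}$$

When $f\le e^B$ and $B\ge\ell^5$, we call an event *negligible* if its $\pi$-probability is at most $e^{-2B}$. Such events contribute less than any power of $1/n$ to the expectations below, and we discard them.

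**3. The path between two leaves.** Fix $b\in\{1,2\}$. Consider the chain on $\{b,b+1,\dots\}$ that moves from $d$ up at rate $d$, moves down at rate $d-b$, and is killed at rate $d$. The backward equation shows that it survives to time $u$ with probability
$$\beta(u)^bz(u)^d,\qquad z'=z^2-3z+1,\quad\beta'=-(1/z-1)\beta,\quad z(0)=\beta(0)=1 .\tag{3.1}$$
Now $z(u)$ decreases exponentially fast to $z_*=\varphi^{-2}<1/2$, and $1/z_*-1=\varphi$. Hence $\beta(u)\le\min(1,Ce^{-\varphi u})$. Fix an integer $u_*$ with $z(u_*)<1/2$. A binary tree has at most $2^d$ edges at distance $d$ from a leaf, so sums of $z(u)^{\rm distance}$ are bounded when $u\ge u_*$.

LEMMA 3.1. *Let $d_t$ be the distance between leaves $i$ and $j$ in $X_t$, and let $\sigma$ be the first time the path between them is cut.*

(i) *The process $Y_t=z_*^{d_t}\mathbf 1\{t<\sigma\}$ has drift $-2\varphi Y_t+O(1/N)$.*

(ii) *For fixed $u$ and $M$, $\mathbb P\{d_u\le M\}\le Ce^{-2\varphi u}+o(1)$, uniformly in $X_0,i,j$.*

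PROOF. A path of length $d$ has $d-1$ side subtrees, with $N-d$ edges in all. Counting pairs $(e,g)$ shows that it is cut at rate $d$, lengthened at rate $d(N-2d+1)/(N-1)$, and shortened at rate $(d-2)(N-d)/(N-1)$. Part (i) follows because $z_*+1/z_*=3$.

The sum of the new values of $z_*^d$ over all moves that cut the path is bounded. Thus $E[z_*^{d_u};\sigma\le u]\le Cu/N$, and for (ii) it remains to bound $\mathbb P\{\sigma>u,\ d_u\le M\}$. For bounded $d_0$ the rates converge to those of (3.1) with $b=2$. For large $d_0$, the path is cut before it shrinks to length $M$ except with probability at most $2^{M-d_0}$. □

PROPOSITION 3.2. *If $t=\ell/2\varphi-x_n\ge0$ with $x_n\to\infty$, then $\min_T\|P_t(T,\cdot)-\pi\|_{\rm TV}\to1$.*

PROOF. Removing pairs of sibling leaves inductively shows that $T$ contains $\lfloor n/2\rfloor$ vertex-disjoint paths between leaves. At least $n/4$ of them have length at most 8. Let $\Phi_t$ be the sum of $Y_t$ over these paths.

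Uncut paths remain disjoint, so a move affects boundedly many of them. Hence $\Phi$ has drift $-2\varphi\Phi+O(1)$ and quadratic variation rate at most $C\Phi$. With $m=e^{-2\varphi t}\Phi_0\to\infty$, this gives $E\Phi_t=m+O(1)$ and $\operatorname{Var}\Phi_t\le Cm$.

The sum of $z_*^{\rm distance}$ over the same pairs is a function of $X_t$ and is at least $\Phi_t$. Its $\pi$-mean is bounded, since $E_\pi z_*^{d(i,j)}\le C/n$ by symmetry of the labels. □

**4. A logarithmic Sobolev inequality for shapes.** The following crude estimate handles the beginning and the end of the mixing of the shape.

PROPOSITION 4.1. *Fix $A$, and let $f\le e^B$ be a shape density.*

(i) *If $\ell^5\le B\le\ell^A$, then $\operatorname{Ent}f\le C_A(\log\ell)^2\mathcal E(f)+1/n$.*

(ii) *If $N\ell^{-A}\le B\le N$, then $\operatorname{Ent}f\le C_A\ell^{1/3}\mathcal E(f)+CB\ell^{-1/4}$.*

PROOF. *The exploration.* Flag the nodes independently with probability $\eta$, where $\eta=N^{-1/2}B^{-5}$ in case (i) and $\eta=0$ in case (ii). A flagged node without flagged ancestors is *delayed*. Delayed nodes and their descendants are *late*, and the other nodes are *early*.

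Reveal the early nodes generation by generation, from left to right. Then do the same with the late nodes, taking the delayed nodes as generation 0. A node is *active* if it is unrevealed and has no unrevealed ancestor. The flags of active nodes are known.

Just before $v$ is revealed, let $a_v$ nodes be active and $r_v$ be unrevealed, of which $j_v$ are internal. Let $c_v$ be the size of the generation of $v$ plus that of the preceding one in the same phase. The step is deterministic unless $a_v\ge2$ and $j_v\ge1$. In that case, counting forests shows that $v$ is internal with conditional $\pi$-probability
$$p=\frac{j_v(a_v+1)}{a_v(r_v-1)}\in\Big[\frac{j_v}{r_v},\frac34\Big].$$

*Steps that can be ignored.* Put $K=B^2$ in case (i), and $K=C_1B$ with $C_1$ large in case (ii). If $c_v\ge K$ and $a_v\le c_v/10$, the number of active nodes has fallen by at least $0.4c_v$ within $c_v$ steps. This is negligible by Hoeffding's inequality, so we may assume that
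$$c_v<K\ \text{ or }\ a_v>c_v/10,\qquad\text{and hence}\qquad c_v/r_v\le10+K/r_v.\tag{4.1}$$

In case (i) we may similarly assume that $j_v\ge r_v/10$ whenever $r_v\ge K$, and that $h\le B\sqrt N$. A given node is then late with probability at most $2B^{-4}$.

We may also assume in case (i) that at least $k:=NB^{-14}$ nodes are late. To see this, divide the depth-first sequence of signs into stretches of length $2k$. With probability at least $c$, the partial sums gain $2\sqrt k$ in the first half of a stretch and never lose more than $\sqrt k$ in the second. This produces $c\sqrt k$ nodes with $|T_v|\ge k$. Outside a negligible event there are therefore $c\sqrt NB^7$ such nodes, and the event that none is flagged is negligible.

Call a step *regular* if $a_v\ge c_v/\Lambda$ and $j_v\ge r_v/\Lambda$. In case (i) take $\Lambda=10K$, so that all random steps are regular.

In case (ii) take $\Lambda=\ell^{A+2}$, and stop exploring once $r_v\le B\ell^{-1/4}$ or $j_v\le N/\Lambda$. The unrevealed part has at most $\binom{r_v}{j_v}$ possible values. There are at most $2N/\Lambda$ irregular steps before we stop, each contributing at most $\log N$ in the chain rule for entropy. Together these account for at most $CB\ell^{-1/4}$.

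*Coupling the two outcomes of a regular step.* Take a tree in which $v$ is internal, and a uniform unrevealed leaf $u$. If $u$ lies below a child $c$ of $v$, exchange $T_c$ with the subtree at a uniformly chosen active node $w\neq v$. The $a_v+1$ subtrees involved are exchangeable, so the tree and $u$ are now uniform subject to $u\notin T_v$. Then exchange $T_v$ and $u$. The result is uniform given the past and given that $v$ is a leaf.

By inequality (a), the regular steps contribute at most $C\log\Lambda$ times the expected weighted sum of squared increments of $\sqrt f$ under two kinds of exchange:

(I) $T_u$ with $T_v$, for $u$ unrevealed and outside $T_v$, with weight $1/r_v$;

(II) $T_c$ with $T_w$, with weight $1/a_v$.

An exchange preserves the past, so this expected sum is symmetric in the two trees. We may omit exchanges of siblings. Let $U$ be the first subtree listed, $U'$ the second, and $R^\circ$ the tree with both pruned. Park $U$, obtaining $T_1$. Moving $U'$ to one of the three highest edges then gives either $(U',(U,R^\circ))$ or $(U,(U',R^\circ))$, and the same two trees are reached from the exchanged tree.

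By (2.3), it suffices to bound the total weight received by each term $\nabla$, averaged over the flags. We need the bound $C_A\log\ell$ in case (i) and $C_A\ell^{1/4}$ in case (ii).

*The first move.* In (II) the weight is at most 1. In (I) it is the sum of $1/r_v$ over the steps before $u$. Early steps give at most $C_A\log\ell$. Late steps give at most $C\ell$, and only if $u$ is late.

*The second move.* Let $R$ be $T$ with $U$ pruned. Given $T_1$, the tree $T$ is determined, up to a choice of side, by the node $y$ of $R$ above which $U$ is attached. Let the new parent $x$ of $U$ inherit the flag of $y$, and give $y$ a fresh flag. The explorations of $T$ and $R$ then agree until they reach $x$ and $y$.

In (II) we have $x=v$. The weight is thus at most twice the sum of $1/a_y$ over the steps $y$ of $R$ at which $a_y\ge c_y/\Lambda$ and $w$ is active. Each generation contributes at most $2+\log\Lambda$, since its unrevealed members are active. The node $w$ is active during at most two generations unless it is delayed. That has probability at most $\eta$ and involves at most $h+2$ generations.

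In (I) we fix $v$ and sum over $y$. There are three cases.

- The node $x$ comes after $v$. There are at most $r_v(R)\le r_v(T)$ such $y$, contributing $O(1)$.
- The node $x$ comes before $v$, and $u$ is not delayed. Then $y$ is in the generation of $v$ or the preceding one, and is not an ancestor of $v$. There are at most $c_v(R)\le c_v(T)+2$ choices. By (4.1) they contribute $O(\ell^{1/4})$ in case (ii). In case (i) they contribute $O(1)$ if $v$ is early and $O(B^2)$ if it is late, hence $O(1)$ on average.
- The node $x$ comes before $v$, and $u$ is delayed. Then $v$ is early or delayed, and the contribution is $O(\eta B^{14}+\eta^2N)=O(1)$. □

**5. Cutting a tree into tiles.** In this section and the next, $f\le e^B$ is a shape density and
$$q=\ell^{-\kappa}\ (\kappa\ge8\text{ fixed}),\qquad q^{-4}\le B\le q^5N,\qquad\delta:=q^{1/8}(I(f)+B).$$

Place an independent number of *marks* on each edge of the planted tree, equal to $k$ with probability $(1-q)q^k$. Let $m$ be the total number. We may assume that $m\le N$. Cutting at the marks gives $m+1$ plane binary trees, the *tiles*, in which each mark appears as an ordinary leaf of the tile above it. Give the tiles independent uniform labels in $[0,1]$, and let $\Gamma$ be the set of labeled tiles.

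Given $\Gamma$, the marked tree is uniform under $\pi$ among all *assemblies*. An assembly consists of a set $Z$ of $m$ tile leaves and a way of attaching tiles to them that produces a single tree. Any tile may be the root tile.

Suppose that we have $k+1$ components with $k\geq1$ vacant places in all. Some component has no vacant place, and it can go to any of the $k$ places. By induction there are $k!$ completions. This is Prüfer's argument.

LEMMA 5.1. *We have $\Delta:=E_\pi\operatorname{Ent}(f\mid\Gamma)\le Cq\ell^2\mathcal E(f)+1$.*

PROOF. We use the following exchange between a place $s$ holding a subtree $A$ and a place $s'$ not in $A$. If $s$ is not below $s'$, interchange their contents. Otherwise write $T=U\circ U'\circ A$, where $U$ is the part above $s'$ and $U'$ is the part between $s'$ and $s$, and replace it by $U'\circ U\circ A$. In both cases $A$ ends at $s'$, and the operation is reversible.

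First reveal $Z$, which is uniform. Use inequality (c), coupling neighboring sets by exchanging a true leaf $A$ with the subtree below a mark $s'$.

Then make the attachments one at a time. Among the components with no vacant place, always attach the one whose largest label is smallest. Its place $s$ is uniform among the $k(s)$ vacant ones. Use inequality (b), coupling two choices $s,s'$ by the exchange.

Thus $\Delta$ is at most $C\ell$ times an expected weighted sum of squared increments of $\sqrt f$. The weights are $O(1/n)$ in the first stage. In the second stage they are $1/k(s)$, for $s'$ still vacant when $s$ is filled.

Given such a pair, park the subtree below $s'$ to get $T_1$. Then regraft $A$ on a uniform edge of $T_1$ with $A$ pruned, to get $T_2$. Apart from trivial exchanges, the unordered tree $T_2$ has the same law for the original and the exchanged tree. By symmetry it suffices to bound the weights of these two moves.

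For the first move, a given mark $s'$ receives weight at most $C+\sum_k1/k\le C\ell$. A given edge therefore receives $Cq\ell$ on average, and (2.3) applies.

For the second move, fix the unrooted tree $T_1$ and the edge $e$ above $A$. Once $\rho$ is chosen, the parked subtree is one of the two subtrees next to $\rho$. Its former position $y$ determines $T$. So each move $(e,g)$ receives weight
$$\frac1{n(N-|A|-1)}\sum_\rho\sum_yw(\rho,y),\tag{5.1}$$
where $w$ is the weight averaged over marks and labels. We show that (5.1) is at most $Cq\ell/N$. In the first stage this is clear, since $w\le Cq/n$. The second stage has two cases.

Suppose that $s$ is below $s'$. All marks between them are vacant, so $w\le Cq/\operatorname{dist}(\rho,e)$. The position $y$ lies in the subtree next to $\rho$ that does not contain $A$. For leaves $\rho$ at a given distance from $e$, these subtrees are disjoint from each other and from $A$. Summing over the distance gives the bound.

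Suppose that $s$ is not below $s'$. Give each mark the label of the tile just below it. Call a mark *high* if its label exceeds all labels at or below $s$. When $s$ is filled, the vacant marks are those at or above $s$ or a high mark.

Carry the marks from $T$ to $T_1$, letting the edge above the former parent of the parked subtree become the top edge. Let $\mathcal K$ be the set of marks on the subtree of $T_1$ spanned by $s$ and the high marks. Then $s'\in\mathcal K$, and every mark of $\mathcal K$ is vacant in $T$, so $k(s)\ge|\mathcal K|$. The set $\mathcal K$ involves neither $\rho$ nor $y$, and each edge carries $s'$ for at most two choices of $\rho$. Therefore
$$\sum_\rho\max_yw(\rho,y)\le2E\sum_{s\text{ on }e}\ \sum_{s'\in\mathcal K}|\mathcal K|^{-1}\le Cq .$$
As $y$ has at most $N-|A|-1$ values, the bound follows. □

We next control three features of the geometry. They are the height $h$ and
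$$W=\frac1N\sum_v(h(T_v)+1),\qquad V=\frac1N\sum_uV(u),\quad\text{where }V(u)=\sum_v(1-q)^{\operatorname{dist}(u,v)} .$$

LEMMA 5.2. *We have $E_\mu h^2/N\le C\ell^2q^{1/8}\delta$ and $E_\mu W+E_\mu V\le C\ell^2\delta$.*

PROOF. For dyadic $k$, consider the maximal subtrees $T_v$ with $k/2<|T_v|\le k$. There are at most $2N/k$ of them. Under $\pi$ they are independent and uniform given their sizes and the rest of the tree. By (2.5), outside a negligible event,
$$\sum(h(T_v)+1)^2\le C(kB+N).\tag{5.2}$$
In each of these subtrees, the nodes with more than $k/2$ nodes in their subtree form a path. Cauchy–Schwarz and summation over $k$ show that at most $C(\ell\sqrt{NB}+Nq^{1/4})\le CNq^{1/4}$ nodes have $|T_v|>q^{-1/2}$.

Let $m'$ be the number of tiles with a leaf in $Z$. It follows that $E[m'\mid T]\le CNq^{5/4}$. Let $H$ be the largest number of marks on a path from the root.

Given $\Gamma$ and $Z$, a specified chain of $k$ attachments has $\pi$-probability $(m-k)!/m!$. Apply Maclaurin's inequality to the numbers of marks in the $m'$ tiles. When $m'\le m/2$, it gives
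$$\pi\{H\ge k\mid\Gamma,Z\}\le(m+1)\prod_{j<k}\frac{(1-j/m')_+}{1-j/m}\le(m+1)e^{-k(k-1)/4m'} .$$
Take $m_*=C'Nq^{5/4}$ with $C'$ large. The conditional entropy inequality yields
$$E_\mu[H^2;\ m'\le m_*\le m/2]\le Cm_*(\Delta+\ell).$$
Given $T$ with $h\ge C/q$, with probability at least $1/2$ both this event and $H\ge qh/2$ occur. Lemma 5.1 now gives $E_\mu h^2/N\le C(q^{1/4}\ell^2I(f)+q^{-3/4}\ell)$, which is the first claim.

For $W$, use (5.2) when $k\le q^{1/8}N$, and bound each height by $h$ for larger $k$. This gives $W\le C(q^{1/8}B+\ell+q^{-1/8}(h+1)^2/N)$.

For $V$, note that $NV\le CE[\sum|t|^2\mid T]$, where the sum is over tiles $t$. Under $\gamma$, the tiles in order of exploration are independent Galton–Watson trees with branching probability $(1-q)/2$. Their sizes have tails $Ce^{-cq^2k}$. Outside a negligible event, the tiles larger than $q^{-3}\ell$ therefore have total size at most $CBq^{-2}$. Hence $E_\mu V\le C(q^{-3}\ell+B^2q^{-4}/N)\le C\ell qB$. □

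**6. The decay of entropy.** A *pattern* $F$ is a finite set of words in $\{0,1\}$ that is closed under prefixes. Let $F_0,F_1$ be its subpatterns below the root. Put $\chi_\varnothing=1$. If $F$ is the root alone, let $\chi_F(a)$ be $1$ or $-1$ as the root of the plane tree $a$ is internal or a leaf. Otherwise put
$$\chi_F(a)=\sqrt2\,\mathbf 1\{\text{the root of $a$ is internal}\}\,\chi_{F_0}(a_0)\chi_{F_1}(a_1),$$
where $a_0,a_1$ are the left and right subtrees. By induction, the $\chi_F$ with at most $k$ levels form an orthonormal basis under $\gamma$ for the functions of the top $k$ levels.

Let $\bar\chi_F$ be the average of $\chi_F$ over plane orderings. Fix an integer $L$ and set
$$y_F=\frac1N\sum_v\bar\chi_F(T_v),\qquad S=\sum y_F^2 ,$$
where the last sum is over *branched* patterns ($F_0,F_1\ne\varnothing$) with at most $L$ levels. Thus $S$ measures the dependence between sibling subtrees.

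The one-node pattern has $y_F=-1/N$. If $F$ has exactly one nonempty subpattern $F'$, then
$$y_F=y_{F'}/\sqrt2+O_L(1/N).\tag{6.1}$$
By (2.4), outside a negligible event $y_F=o(1)$ for each of the finitely many nonempty patterns that we use.

LEMMA 6.1. *For $0<\varepsilon<1$, $\ \operatorname{Ent}f\le(\frac12+\varepsilon)NE_\mu S+\frac C{\varepsilon L}I(f)+C_{L,\varepsilon}\ell^3\delta$.*

PROOF. *Blocks.* Call the $N'=N+m$ nodes of the tiles *slots*. The *type* of a slot records whether it is internal in its tile and, if so, the top $L$ levels of its left subtree within the tile. Let $p$ be the law of the type of the root of a Galton–Watson tree with branching probability $(1-q)/2$.

Given the unordered planted tree, let $\hat p$ be the law of the type of a uniform node, after ordering the tree at random and turning each node into a leaf with probability $q$. On the negligible event just mentioned, put $\hat p=p$.

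Turning nodes into leaves can only decrease a $\chi^2$ divergence. So $\chi^2(\hat p\mid p)$ is at most $\sum y_F^2$ over the nonempty patterns visible in a type. Apart from paths, each such pattern consists of a left step, $k<L$ further steps, and a branched pattern. By (6.1),
$$\chi^2(\hat p\mid p)\le(L/2+o(1))S+1/N.\tag{6.2}$$

Partition each tile into *blocks*. A block consists of its starting slot and the slots recorded in the type of that slot. One block starts at the root of the tile, and a new one starts at each slot just below a block.

Along a given path in a randomly ordered tile, starting slots form a renewal process with equally likely steps $1$ and $L+1$. The distance from a node up to the nearest mark is geometric. So, given the unordered planted tree, a node starts a block of a nonroot tile with probability at most $(1+o(1))/(1+L/2)$.

Reveal $m$ and the root tile. Then reveal the other tiles in increasing order of label, announcing each label and then the types of the blocks one at a time. For the block at $x$, let $\nu_x$ be the conditional $\mu$-law of its type given the past, and let $p_x$ be the conditional expectation of $\hat p$.

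Given $m$, the $\pi$-probability of a list of tiles is proportional to the number of leaves of the root tile. It is therefore at least $1/2N$ times the probability of that list for independent Galton–Watson tiles, under which the types of blocks are independent with law $p$. The root tile has expected size at most $CE_\mu V$, since $\rho$ is uniform. The chain rule gives
$$\operatorname{Ent}f\le\Delta+C(\ell+E_\mu V)+E_\mu\sum_x\operatorname{KL}(\nu_x\mid p).\tag{6.3}$$
We omit the blocks whose tile has label above $1-1/n$, at a cost $O_L(1)$.

Put $\mathcal D_x=\sum_aD(\nu_x(a),p_x(a))$, summed over the types $a$ other than a leaf. A leaf has probability close to $1/2$, so $\operatorname{KL}(\nu_x\mid p_x)\le C\mathcal D_x$. Write
$$\operatorname{KL}(\nu_x\mid p)=\operatorname{KL}(\nu_x\mid p_x)+\sum(\nu_x-p_x)\log(p_x/p)+\operatorname{KL}(p_x\mid p).$$
Since $p_x/p\to1$ uniformly, the entropy inequality applied to a multiple $c\varepsilon$ of the middle term gives
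$$\operatorname{KL}(\nu_x\mid p)\le(C/\varepsilon)\mathcal D_x+(\tfrac12+\tfrac\varepsilon2)\chi^2(p_x\mid p).$$
By Jensen's inequality, (6.2) and the density of starting slots,
$$E_\mu\sum_x\chi^2(p_x\mid p)\le NE_\mu S+C .$$
It remains to prove that
$$E_\mu\sum_x\mathcal D_x\le(C/L)I(f)+C_L\ell^3\delta.\tag{6.4}$$

*Moves that preserve the past.* For an internal slot $x$, let $A(x)$ be the set of slots in its left subtree in the whole marked tree, and put $R(x)=N'-|A(x)|-1$. Remove $x$ together with $A(x)$, letting its right subtree take its place. Reinsert it in another slot, whose former content becomes its right subtree. This is an SPR move. It preserves the $\pi$-probability of the marked tree, the type of the moved node, and $R$.

Suppose that $x$ starts a block in a tile with label $\tau$. Allow every target slot outside $A(x)$ in a later tile, with weight $1/((1-\tau)R(x))$. These moves do not change the past at $x$.

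Consider an unrooted move $(e,g)$ in which the side containing $g$ has $r$ edges. That side contains $\rho$ with probability $O(r/N)$. The parent of the moved subtree starts a block with probability $O(1/L)$. Averaging over the labels gives a weight $O(1/r)$ for each target slot, and $g$ carries $O(q)$ extra slots on average. So the move receives total weight $O(1/(LN))$. The weighted sum of $D(f(T),f(T'))$ over the allowed moves $T\to T'$ thus has $\pi$-mean at most $(C/L)I(f)$.

Apply (2.1) with $\psi=\psi_x(a)$, where $a$ is the type of the moved node and
$$\psi_x(a)=\log\frac{\nu_x(a)+p_x(a)}{2p_x(a)} .$$
Put $\psi_x(\text{leaf})=0$. Summing the terms involving $f(T')$ over the reverse moves, we obtain
$$E_\mu\sum_x\Big[\alpha_x\psi_x(\text{type of }x)-\sum_a\tilde p_x(a)\big(e^{\psi_x(a)}-1\big)\Big]\le\frac CLI(f).\tag{6.5}$$
Here $\alpha_x$ is the total weight of the targets for $x$, taken to be 1 when $x$ is a leaf, and
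$$\tilde p_x(a)=\sum_{x'\text{ of type }a}\frac{\mathbf 1\{x'\text{ is in a later tile},\ x\notin A(x')\}}{(1-\tau)R(x')} .$$

Suppose that we replace $\alpha_x$ by 1 and $\tilde p_x$ by $\hat p$. By concavity of (2.1) in $e^\psi$, the bracket then has conditional mean at least $\mathcal D_x/2$. Also $|\psi_x|+|e^{\psi_x}-1|\le C_L\sqrt{\mathcal D_x}$. So (6.4) follows from (6.5) and Cauchy–Schwarz once we show that
$$E_\mu\sum_x\Big[(\alpha_x-1)^2+\sum_{a\neq\rm leaf}(\tilde p_x(a)-\hat p(a))^2\Big]\le C_L\ell^3\delta.\tag{6.6}$$

*The errors.* Let $N_a$ be the number of slots of type $a$, and put
$$\xi_x=\sum_{x'\text{ internal}}\Big|\frac{\mathbf 1\{x\notin A(x')\}}{R(x')}-\frac1{N'}\Big| .$$
Given the marked tree and $\tau$, the other nonroot tiles are later independently with probability $1-\tau$. Compute means and variances, and integrate $1/(1-\tau)$ up to $1-1/n$. The mean of the bracket in (6.6) over the labels is then at most $C_L\ell$ times
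$$\mathbf 1\{x\text{ internal}\}\sum_t\frac{|t\setminus A(x)|^2}{R(x)^2}+\sum_t\frac{|t|^2}{N^2}+\sum_{a\neq\rm leaf}\Big(\frac{N_a}{N'}-\hat p(a)\Big)^2+\xi_x^2 ,$$
where $t$ runs over tiles. We sum these four terms over all slots $x$.

The second has mean at most $CE_\mu V$. The third has mean $O_L(1)$, because types depend locally on independent marks and orderings.

For the first, write $r_e(u)$ for the number of edges on the side of $e$ that contains the edge $u$. Averaging over the marks and over $\rho$ gives at most
$$\frac CN\sum_uV(u)\sum_{e\ne u}\frac1{r_e(u)}\le C\ell V ,$$
since the smaller sides containing $u$ are nested.

For the fourth, call $x'$ *heavy* if its left subtree has more than $N/2$ nodes. The heavy nodes lie on one path. The other nodes, and those with $x\in A(x')$, contribute $O((h+1)/N)$ to $\xi_x$. Expanding the square gives
$$\sum_x\xi_x^2\le\frac{C(h+1)^2}N+C\sum_{x'\text{ heavy}}\frac{\operatorname{depth}(x')+1}{R(x')} .$$
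Averaged over $\rho$, the last sum is at most $C/N$ times the sum over all edges of one plus the height of the smaller side. Each smaller side is a subtree $T_v$ with probability at least $c$, so this is at most $C$ times the average of $W$ over $\rho$. Lemma 5.2 now gives (6.6). □

LEMMA 6.2. *For $\varepsilon>0$, $\ (2-\varepsilon)NE_\mu S\le I(f)+C_{L,\varepsilon}\ell^3\delta$.*

PROOF. Keep only the moves in which the moving subtree does not contain $\rho$. This family is closed under reversal. If $\psi$ changes sign when a move is reversed, then (2.1) gives
$$I(f)\ge\frac1{N-1}E_\mu\sum_{\rm moves}(\psi+1-e^{-\psi}).\tag{6.7}$$
Put $J(a,a')=\sqrt2\sum y_F\,\bar\chi_{F_0}(a)\bar\chi_{F_1}(a')$, summed over the patterns in $S$. For a move of $T_v$ take
$$\psi=J(T_v,\text{old sibling subtree})-J(T_v,\text{new sibling subtree}),$$
with each $y_F$ averaged over the trees before and after the move.

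A move changes $y_F$ by $O_L(1/N)$. When the target is $u$, the new sibling subtree agrees with $T_u$ in its top $L$ levels, except for $O_L(1)$ values of $u$. Ignoring these two effects costs $O_L(1)$. Extending the sum to targets inside $T_v$ costs $O_L(h\sqrt S)$, because $\sum_v|T_v|\le N(h+1)$.

We have $\psi=o(1)$, so $\psi+1-e^{-\psi}=2\psi-(\frac12+o(1))\psi^2$. For the linear term, with $v'$ the sibling of $v$,
$$\sum_vJ(T_v,T_{v'})=2NS,\qquad\frac1N\sum_{v,u}J(T_v,T_u)=\sqrt2N\sum y_Fy_{F_0}y_{F_1}=o(NS)+O_L(1).$$
Under $\gamma\otimes\gamma$, the function $J$ is centered in each variable and $\|J\|_2^2\le2S$. By (2.4), the empirical law of the top levels of $(T_v,T_{v'},T_u)$ converges to $\gamma^{\otimes3}$. Hence $N^{-1}\sum_{v,u}\psi^2\le(4+o(1))NS$.

The right side of (6.7) is thus at least $E_\mu[(2-o(1))NS-C_Lh\sqrt S]-C_L$. Now use $C_Lh\sqrt S\le\frac\varepsilon2NS+C_{L,\varepsilon}h^2/N$ and Lemma 5.2. □

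THEOREM 6.3. *The following hold uniformly in $X_0$.*

(i) *For each $A$, at some time $O_A(\ell^{1/2})$ the law of the shape of $X$ is within $o(1)$ in total variation of a law with density at most $\exp(N\ell^{-A})$.*

(ii) *For each $\varepsilon>0$, at time $(\frac14+\varepsilon)\ell$ it is within $o(1)$ of its stationary law.*

PROOF. Every shape density is at most $2^N$, and $P_t$ preserves a bound $f\le e^B$. Suppose that $N\ell^{-A}\le B\le N$. By Proposition 4.1(ii), after time $\ell^{1/2}$ the entropy is at most $CB\ell^{-1/4}$. By (2.2), conditioning on an event of probability $1-O(\ell^{-1/8})$ replaces $B$ by $B\ell^{-1/8}$. A bounded number of repetitions proves (i).

For (ii), fix $\varepsilon'>0$ and $A\geq5$, and take $\kappa=8(A+4)$. With $L$ large, Lemmas 6.1 and 6.2 give
$$\operatorname{Ent}f\le(\tfrac14+\varepsilon')I(f)+B\ell^{-A}\qquad\text{whenever }f\le e^B,\quad\ell^{4\kappa}\le B\le N\ell^{-5\kappa}.$$
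By (i) we may start in this range. After time $(\frac14+\varepsilon')A\log\ell$ the entropy is at most $2B\ell^{-A}$. Conditioning then replaces $B$ by $B\ell^{2-A}$, at a cost $O(\ell^{-2})$ in total variation.

After at most $1+\ell/((A-2)\log\ell)$ rounds we have $B\le\ell^{4\kappa}$. The time used is at most $(\frac14+\varepsilon'+o(1))\ell A/(A-2)$. By Proposition 4.1(i), a further time $(\log\ell)^4$ makes the entropy $o(1)$. Take $\varepsilon'$ small and $A$ large. □

**7. Exchanging two labels.** A *fringe subtree* is one side of an edge together with that edge, its *stem*. To avoid automorphisms, give $X$ a uniform plane embedding, make each regraft on a uniformly chosen side, and draw a fresh embedding at every integer time.

Let $\mathbf G$ be the set of plane trees in which, for every $a$ with $|a|\le\ell^{1/8}$, the number of fringe subtrees of shape $a$ is within $N\ell^{-1/8}$ of $\gamma(a)N$. Fix an integer $s$. Call $T$ *stable* if, started from $T$, the process stays in $\mathbf G$ up to time $s$ with probability at least $1-1/n$. This property does not depend on the labels. By (2.4) and a union bound over the jumps of the stationary process,
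$$\pi\{\text{unstable}\}\le\exp(-cN\ell^{-1/2}).\tag{7.1}$$

PROPOSITION 7.1. *For each fixed $s$ and all large $n$, every stable $T$ and all leaves $i\neq j$ satisfy*
$$\|P_s(T,\cdot)-P_s((i\,j)T,\cdot)\|_{\rm TV}\le Cs^3e^{-2\varphi s}.$$

Below, limits in $n$ are uniform over starting trees from which $X$ stays in $\mathbf G$ with probability $1-o(1)$. We first describe the local limits of the dynamics.

A *bush* is a finite tree with a stem that evolves as follows. On each edge, including the stem, an independent $\gamma$-tree is grafted at rate 1. Each edge other than the stem is cut at rate 1, and the part below it is removed. This chain is reversible for $\gamma$. The function $\min(1,\log|a|/\log M)$ has Dirichlet energy at most
$$\frac C{\log^2M}\sum_{k<M}k^{-3/2}\cdot k\cdot k^{-1/2}\le\frac C{\log M}.$$
The chain is therefore recurrent, and in particular it does not explode.

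Fix a large integer $L$, unrelated to that of Section 6. A *frame* is a finite tree with a stem and a distinguished leaf. Its *spine* is the path from this leaf through the stem, and its *depth* is the number of subtrees hanging off the spine. The frame process $\Xi$ has three kinds of jumps.

- An *arrival*: at rate 1 on each edge, an independent $\gamma$-tree is grafted.
- A *departure*: at rate 1 for each edge off the spine, the piece below it is removed.
- A *release*: at rate 1 for each spine edge, the piece below it is kept and the rest is discarded. The piece is placed at the bottom of a new spine carrying $L$ independent $\gamma$-trees.

The embedding of $\Xi$ is refreshed at integer times.

A fringe subtree of $X$ with a distinguished leaf can be followed in the same way. After a release we take the subtree $L$ levels above the regrafted piece. In $\mathbf G$, the rates of all these jumps converge to those of $\Xi$ (compare [2]). Since $\Xi$ does not explode, any fixed number of disjoint frames of bounded size converge to independent copies of $\Xi$ on $[0,s]$. With probability $1-o(1)$ they stay disjoint and no leaf enters them twice.

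Write $o_L(1)$ for a quantity that tends to 0 as $L\to\infty$ with $s$ fixed. Started from depth $L$, the process has $O_s(L)$ releases on average. After each, the depth falls by $L/2$ before the next with probability at most $2^{-L/2}$. So it stays at least $L/2$ with probability $1-o_L(1)$.

LEMMA 7.2. *Given $L$ and $\varepsilon>0$, there is an $M$ such that any given leaf $i$ lies at depth $L$ in a fringe subtree of $X_{u_*+1}$ with at most $M$ nodes, with probability at least $1-\varepsilon-o(1)$.*

PROOF. Choose $L_0$ large and then $L_1$ much larger. We maintain a set of edges called *ports*, initially the edges at distance $L_0$ from $i$. The *local part* is the component of $i$ when the ports are deleted. The *core* is the union of the paths from $i$ through the ports, and the rest of the local part consists of bushes. The *leg* of a port is the part of its path shared with no other port. When a port is subdivided, its far half remains the port.

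When a core edge is cut, discard the ports at or beyond it. If the side containing $i$ is the one that moves, add to the local part the fringe subtree $L_1$ levels above the regrafted piece, and make its stem a *new* port. The number of ports never increases, and it is at most $2^{L_0}$.

Grafts lengthen the core at a rate at most its length. A cut on a leg lengthens it only if the cut is among the last $L_1$ edges. Any other cut that lengthens it reduces the number of ports. So the expected length of the core, and the expected number of its cuts, are at most $C_{L_0}L_1^2$ up to time $u_*+1$. New bushes have tight sizes and do not explode, so the size of the local part is tight.

By comparison with (3.1) for $b=1$, some original port remains at time $u_*$ with probability at most $(2z(u_*))^{L_0}+o(1)$. The leg of a new port shrinks to $L_1/2$ before being cut with probability at most $2^{-L_1/2}$. We may thus assume that after time $u_*$ all legs have length at least $L_1/2$.

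While two ports remain, one of them has at most half of the tree beyond it. It is removed without replacement at rate at least $L_1/5$. With probability close to 1, a single port remains at time $u_*+1$. The local part is then a fringe subtree in which $i$ has depth greater than $L$. □

LEMMA 7.3. *For integers $1\le u\le s$, the laws of $\Xi_u$ from any two frames of depth at least $L/2$ are within $Ce^{-2\varphi u}+o_L(1)$ in total variation.*

PROOF. The subtrees created beside the spine are stationary bushes. We show that each original side subtree soon disappears or becomes one too.

Follow its stem as a path that gains and loses $\gamma$-bushes. By (3.1) with $b=1$, the time until this path is cut has tail $Ce^{-\varphi u}$. Whatever is left after that is a path whose side subtrees and end are all $\gamma$-bushes. A cut of its first edge removes it, and a cut of its second edge leaves a single $\gamma$-bush. Other events preserve this description or end it sooner. The second stage thus ends at rate at least $2>\varphi$, and the total time has tail $Ce^{-\varphi u}$.

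Independently, the $k$th original side subtree stays in the frame only while the spine below it is uncut. This has probability at most $Ce^{-\varphi u}z(u)^k$. Summing over $k$, some original side subtree is still present and unfinished at time $u$ with probability at most $Ce^{-2\varphi u}$.

Otherwise, conditionally on the events affecting the spine and these paths, the side subtrees are independent with law $\gamma$. It remains to compare the depths, which form a Markov chain. Couple the two chains by using the same cuts on their common lowest spine edges. They meet at the first such cut, which occurs before time 1 with probability $1-o_L(1)$. □

Start $\Xi$ with distinguished leaf $i$, and call the leaves of the first released piece *old*. Follow this piece, with its stem, as it gains arrivals and loses departures. If a release occurs at one of its edges, replace it by the released piece. A *certificate* is the record of these events, from the first release until $i$ is the only old leaf in the subtree being followed.

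LEMMA 7.4. *From depth at least $L/2$, a certificate is complete by time $u$ except with probability $Ce^{-2\varphi u}+o_L(1)$. The set $\{i\}$ is the symmetric difference of the leaf sets of some of the pieces moved in it.*

PROOF. The first release occurs before time 1 with probability $1-o_L(1)$. An old leaf stays with $i$ only while the path between them is uncut. Sum (3.1), with $b=2$, over the old leaves to get the first claim.

Let $\mathcal V$ be the span over $\mathbb Z/2\mathbb Z$ of the leaf sets of the moved pieces. By induction, every maximal subtree without old leaves has its leaf set in $\mathcal V$. Indeed, such subtrees are created by arrivals, altered by arrivals and departures, or formed as unions of earlier ones.

A moved piece that contains an old leaf consists of old leaves and entire subtrees of this kind. Its set of old leaves therefore lies in $\mathcal V$. Consequently so does the set of old leaves remaining with $i$, which is eventually $\{i\}$. □

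PROOF OF PROPOSITION 7.1. Fix $\varepsilon>0$, to be taken small in terms of $s$. Choose $L$ large, and then $M$ as in Lemma 7.2. Wait for the first integer time at which $i$ and $j$ lie in disjoint frames $a_i,a_j$ of depth $L$ and size at most $M$. By Lemmas 3.1(ii) and 7.2, this time exceeds $u$ with probability at most $Ce^{-2\varphi u}+2\varepsilon+o(1)$. We restart the clock there, and reserve the last unit of the remaining time.

*A coupling of frames.* We couple two pairs $(\Xi_i,\Xi_j)$ and $(\Xi_i',\Xi_j')$, each consisting of independent frame processes started from $(a_i,a_j)$.

1. Let the two pairs be equal until the first integer time by which both frames have completed a certificate.
2. Then couple $\Xi_i'$ with $\Xi_j$ and, independently, $\Xi_j'$ with $\Xi_i$, so that each couple coalesces. By [13], two copies of a Markov chain can be made to agree from a randomized stopping time on, with the tail of that time equal to their total variation distance. Lemma 7.3 applies.
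3. After coalescence, wait for each couple to complete another certificate.

Together with the initial wait, these are four successive times, each with conditional tail $Ce^{-2\varphi u}$ outside events of small total probability. They are over before the reserved unit except with probability $Cs^3e^{-2\varphi s}+O_s(\varepsilon)+o(1)$.

Divide time into windows of length $\tau$, where $1/\tau$ is a large integer. The *itinerary* of a frame lists its jumps and re-embeddings before the reserved unit, with each jump time replaced by its window. Let $\theta,\theta'$ be the itineraries of the two pairs. Let $Q$ be their common law, and let $\bar Q$ be the joint law of $(\theta,\theta')$ and the times above.

Retain a finite set of successful outcomes in which the sizes and numbers of jumps are bounded and each window contains at most one jump of each pair. We fix the bounds first and then take $\tau$ small. This loses a further probability $\varepsilon$.

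*Switching.* Call a jump of a frame in $X$ *isolated* if no other move in its window has its cut or target within distance 3 of the frame, the moved piece, or the new spine and its side subtrees. These sets are taken in the tree at the start of the window.

Suppose that two isolated moves in one window carry isomorphic pieces. To *switch* them, interchange their cut edges while keeping their times and targets. At the end of the window the tree is the same as before, except that the labels of the two pieces are interchanged. Apply this relabeling to the rest of the trajectory. Switching is an involution that preserves isolation and the law of the trajectory, since all moves have equal rates.

Now suppose that the frames of two leaves $i$ and $k$ have the same itinerary during a certificate, with isolated jumps and no leaf in common. Switch the corresponding moves for the pieces supplied by Lemma 7.4. Each other leaf is interchanged with its counterpart an even number of times. The net effect is exactly the transposition $(i\,k)$.

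*Using two other leaves.* Given a retained outcome and a trajectory $\omega$ of $X$, call a pair of leaves $(k,k')$ *admissible* if:

- its initial frames are copies of $(a_i,a_j)$;
- $(i,j)$ has itinerary $\theta$ and $(k,k')$ has itinerary $\theta'$;
- the pendant edges of $k$ and $k'$ are cut in the last window;
- all these moves are isolated, the four frames stay disjoint, and no leaf enters them twice.

Call the routes of the four leaves in $\omega$ their *tracks*. During the first certificates, exchange the leaves on the tracks of $i$ and $k$, and those on the tracks of $j$ and $k'$. During the last certificates, exchange the leaves on the tracks of $k$ and $j$, and those on the tracks of $k'$ and $i$. Now $i$ ends on the track of $j$ and conversely, while $k$ and $k'$ have also traded tracks. Undo the last fact by switching their two moves in the last window.

The resulting trajectory $\omega'$ ends at the image under $(i\,j)$ of the endpoint of $\omega$. In $\omega'$, the pair $(i,j)$ has itinerary $\theta'$ and $(k,k')$ has itinerary $\theta$. The same switches recover $\omega$. We thus have a measure-preserving bijection onto the trajectories that are admissible with $\theta$ and $\theta'$ interchanged.

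Give this matching of $\omega$ with $\omega'$ the weight
$$\frac{\bar Q(\text{outcome})}{Q(\theta)Q(\theta')\,N^2\gamma(a_i)\gamma(a_j)\tau^2},$$
and let $w(\omega)$ and $w'(\omega')$ be the total weights at its two ends.

There are $(1+o(1))N^2\gamma(a_i)\gamma(a_j)$ pairs with the required initial frames. Drop the fourth condition for a moment. Asymptotic independence of six frames and Chebyshev's inequality show that the proportion of these pairs with a given itinerary $\theta'$ and the two final cuts converges to $(1+O(\tau))Q(\theta')\tau^2$. Hence $w$ and $w'$ are at most $1+O(\tau)$, up to errors that vanish in $L^1$.

Given the itineraries, the fourth condition fails with probability $O(\tau)+o(1)$. The constant here depends on the bounds fixed above but not on $\tau$. So $Ew=Ew'$ is at least the retained probability minus $O(\tau)+o(1)$.

The law of the endpoint under the weight $w'$ is the image under $(i\,j)$ of its law under the weight $w$. Since the chain commutes with relabeling, the distance in the proposition is at most $Cs^3e^{-2\varphi s}+O_s(\varepsilon)+O(\tau)+o(1)$. Take $\varepsilon$ and then $\tau$ small. □

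**8. Cutoff.** We now return to discrete time.

THEOREM 8.1. *Let $t_n=\varphi^{-1}n\log n$. For every $\varepsilon>0$,*
$$\max_{T\in\mathbf T_n}d_n(T,(1+\varepsilon)t_n)\to0 .$$
*If $x_n\to\infty$ and $x_nn\le t_n$, then*
$$\min_{T\in\mathbf T_n}d_n(T,t_n-x_nn)\to1 .$$

PROOF. In time $t$ the process $X$ makes a Poisson number of steps with mean $Nt$, and $N\ell/2\varphi=t_n+O(\ell)$. Distance to stationarity is nonincreasing, so the second claim follows from Proposition 3.2.

For the first claim, choose $s$ so large that the bound $\lambda$ in Proposition 7.1 is at most $\exp(-2\varphi s/(1+\varepsilon/4))$. Let $K(T,\cdot)=\mathbf 1\{T\text{ stable}\}P_s(T,\cdot)$. This kernel commutes with relabeling.

The signed measure $K(T,\cdot)-K((i\,j)T,\cdot)$ changes sign under $(i\,j)$. It is therefore a nonnegative combination of measures $\delta_{T'}-\delta_{(i\,j)T'}$, with total coefficient at most $\lambda$. Iterate this, and write an arbitrary permutation $\sigma$ as a product of at most $n$ transpositions. We get
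$$\|K^k(T,\cdot)-K^k(\sigma T,\cdot)\|_1\le2n\lambda^k ,$$
which tends to 0 for $k=\lceil(1+\varepsilon/2)\ell/(2\varphi s)\rceil$.

Let $t_0=o(\ell)$ be the time in Theorem 6.3(i) for $A=1$. By (7.1), the trees $X_{t_0},X_{t_0+s},\dots,X_{t_0+ks}$ are all stable except with probability
$$o(1)+(k+1)\exp(N/\ell-cN\ell^{-1/2})=o(1).$$
So the law of $X_{t_0+ks}$ is within $o(1)$ of its average over all relabelings. The distance from that average to $\pi$ equals the distance from the law of the shape to its stationary law. This is $o(1)$ by Theorem 6.3(ii), because $1/2\varphi>1/4$.

To pass to discrete time we use Theorem 1.1 of [11]. It implies that, for any finite irreducible reversible chain, the distance to stationarity of $(P^r+P^{r+1})/2$ at some $r=t+O(t^{3/4}\sqrt{\log t})$ exceeds that of $e^{t(P-I)}$ by at most $O(t^{-1/4})$.

Our chain holds with probability at least $\eta=2/(N-1)$. Writing $P=\eta I+(1-\eta)P'$ and comparing binomial laws gives $\|P^r(T,\cdot)-P^{r+1}(T,\cdot)\|_{\rm TV}\le C/\sqrt{r\eta}$. This tends to 0 for $r$ of order $n\log n$, and the first claim follows. □
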